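\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Gaps in the spectrum of the periodic Dirac operator]{On the number of gaps in the spectrum of the periodic Dirac operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bethe--Sommerfeld conjecture is proved for the periodic Dirac operator
$$
\widehat D=\sum_{j=1}^n\Bigl(-i\frac{\partial}{\partial x_j}-A_j\Bigr)\widehat\alpha_j+V\widehat I+\widehat W,\qquad x\in\R^n,\quad n\geq2 .
$$
The potentials are smooth, and $\widehat W$ is any Hermitian matrix function anticommuting with all $\widehat\alpha_j$, for example a mass term. The lattice, the order of the matrices, and the size of the potentials are arbitrary. Every energy $\lambda$ of large modulus lies in at least $c|\lambda|^{(n-1)/2}$ bands, with an arbitrarily small loss in the exponent if $n\equiv1\pmod4$. The corresponding bound is also obtained for the magnetic Schr\"odinger operator with a matrix potential.
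\end{abstract}

\maketitle

In [1], Danilov showed that the periodic Dirac operator in $\R^n$, $n\geq3$, has absolutely continuous spectrum under weak assumptions on the vector potential, so that no spectral band shrinks to a point. Whether the bands overlap is a separate question, which is not considered there. According to the conjecture of Bethe and Sommerfeld [2], a periodic Schr\"odinger operator in dimension $n\geq2$ has only finitely many gaps. For $-\Delta+V$, this was proved in [3,4] for $n=2$, in [5] for $n=3$, in [6] for $n=4$, and by Parnovski [7] for all $n$ and smooth $V$ (see also [8]). Parnovski and Sobolev [9] extended the result to scalar pseudodifferential perturbations, including smooth magnetic potentials. With rough coefficients in the principal part, there can be infinitely many gaps [10].

The closest earlier work is [11]. There the conjecture is proved for a class of periodic systems that can be decoupled into scalar operators, in particular for the two-dimensional Dirac operator (see also [12]). For the usual three-dimensional Dirac operator, both eigenvalues of the symbol are double, and the field couples the two spin states. To our knowledge, the conjecture has remained open for this operator and for its analogues in higher dimensions. We prove it here, together with lower bounds for the multiplicity and the length of the overlap of the bands. These bounds also improve the scalar theory. For $-\Delta+V$ on an arbitrary lattice, they were known for $n\leq4$ [13,14]. For general $n$, an interval of length $c\lambda^{1-n}$ around the energy $\lambda^2$ was placed in one band in [7]. We replace the exponent $1-n$ by $(3-n)/2$, with an arbitrarily small loss if $n\equiv1\pmod4$.

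Our cap construction resembles that of [1], from which we take the criterion for choosing a lattice vector in Lemma 1. One cuts the characteristic sphere into small caps. On each cap a gauge transformation removes the potential, except for an average along a lattice vector $\gamma$. If no short vector of the reciprocal lattice is orthogonal to $\gamma$, this average is small compared with $|\gamma|^{-1}$. In [1] the sphere arises from a complex quasimomentum, whereas here it is the real energy sphere. We also let $\gamma$ vary with the cap and use convexity to confine the momentum, as in Lochak's proof of Nekhoroshev's theorem [15]. The iteration of gauge transformations follows [9,11].

The use of Fourier coefficients of the eigenvalue counting function to detect overlap is due to Dahlberg and Trubowitz [4]. In [4,6,13,14], these coefficients are computed for the free operator and the potential is treated as an error, which restricts the dimension. We compute them for the perturbed operator. Related asymptotic formulas for the spectral function of scalar operators were obtained in [16,17], and propagation over polynomially long times was used for that purpose by Ivrii [17].
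\vskip0.2cm

{\bf 1.} Let $n\geq2$, and let $\Lambda\subset\R^n$ be a lattice with basis $\mathbf a_1,\dots,\mathbf a_n$ and elementary cell $K$ of volume $|K|$. We normalize the reciprocal lattice by
$$
\Lambda^*=\{N\in\R^n:(N,\gamma)\in2\pi\Z\ \text{ for all }\gamma\in\Lambda\}.
$$
The mean value over its elementary cell $K^*$ is denoted by $\langle\cdot\rangle$. All potentials are $\Lambda$-periodic and of class $C^\infty$.

Let $\widehat\alpha_1,\dots,\widehat\alpha_n$ be Hermitian $M\times M$ matrices with $\widehat\alpha_j\widehat\alpha_l+\widehat\alpha_l\widehat\alpha_j=2\delta_{jl}\widehat I$. We put $\widehat\xi=-i\nabla$ and $\widehat D_0=\sum_j\widehat\xi_j\widehat\alpha_j$. The Dirac operator on $L^2(\R^n;{\mathbb C}^M)$ is
\begin{equation}
\widehat D=\widehat D_0-\sum_{j=1}^nA_j\widehat\alpha_j+V\widehat I+\widehat W, \tag{1}
\end{equation}
where $A_j$ and $V$ are real, $\widehat W=\widehat W^*$, and $\widehat W\widehat\alpha_j=-\widehat\alpha_j\widehat W$ for all $j$. Along with it we study
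\begin{equation}
\widehat H=\sum_{j=1}^n(\widehat\xi_j-A_j)^2\,\widehat I+\widehat Q, \tag{2}
\end{equation}
where $\widehat Q$ is any Hermitian $M\times M$ matrix function, $M\geq1$. This includes the Pauli operator.

For a periodic operator $\widehat T$, the fiber $\widehat T(k)$ acts on functions satisfying $u(x+\gamma)=e^{i(k,\gamma)}u(x)$, $\gamma\in\Lambda$. We enumerate the eigenvalues $E_\nu(k)$ of the fibers in nondecreasing order, with multiplicity, and continuously in $k\in\R^n$. For (2), $\nu\in{\mathbb N}$. For (1), $\nu\in\Z$, and the enumeration is unique up to a shift. The bands are the ranges of the functions $E_\nu$.

We fix a number $\sigma$, where $\sigma=(n-1)/2$ if $n\not\equiv1\pmod4$, and $\sigma\in(0,(n-1)/2)$ is arbitrary if $n\equiv1\pmod4$. The positive constants $c$ and $C$ may depend on the operator, the lattice, and $\sigma$, but not on $\lambda$.
\vskip0.2cm

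{\bf Theorem 1.} {\it There are $c>0$ and $\lambda_0>0$ such that, for $|\lambda|\geq\lambda_0$, the interval $\{E:|E-\lambda|\leq c|\lambda|^{\sigma-n+1}\}$ is contained in at least $c|\lambda|^\sigma$ bands of operator $(1)$. In particular, its spectrum has finitely many gaps.}
\vskip0.2cm

{\bf Theorem 2.} {\it There are $c>0$ and $\lambda_0>0$ such that, for $\lambda\geq\lambda_0$, the interval $\{E:|E-\lambda^2|\leq c\lambda^{\sigma-n+2}\}$ is contained in at least $c\lambda^\sigma$ bands of operator $(2)$.}
\vskip0.2cm

{\bf Remark.} Theorem 1 cannot hold for all Hermitian matrix potentials, as the following standard construction shows. Let $\mathcal E$ be a Hermitian line bundle over $\R^2/\Z^2$ with constant magnetic field $2\pi$. The bundle $\mathcal E\oplus\mathcal E^{-1}$ is trivial. In a global unitary frame, its Dirac operator is $\widehat D_0$ plus a smooth periodic Hermitian $4\times4$ potential. The spectrum of this operator on $\R^2$ consists of the Landau levels $\pm\sqrt{4\pi l}$, $l=0,1,\dots$. For $n=3$ and $M=4$, we do not treat the matrix potentials that are absent from (1), namely the axial and tensor ones.
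\vskip0.2cm

Let $\mathcal N(\mu;k)$ be the largest $\nu$ such that $E_\nu(k)\leq\mu$ in case (1), and such that $E_\nu(k)\leq\mu^2$ in case (2). For $\gamma\in\Lambda$ and a periodic function $f$, we write
$$
\mathcal N_\gamma(\mu)=\bigl\langle e^{i(k,\gamma)}\mathcal N(\mu;k)\bigr\rangle,\qquad
\widetilde f(x)=\widetilde f(\gamma;x)=\int_0^1f(x-s\gamma)\,ds .
$$
Thus $\widetilde f$ retains exactly those harmonics $f_Ne^{i(N,x)}$ of $f$ for which $(N,\gamma)=0$. We set $M_0=M/2$ in case (1), and $M_0=M$, $V=0$ in case (2). Finally,
$$
\vartheta_\gamma=\lambda|\gamma|-\frac{(n-1)\pi}4,\qquad
J(\gamma,\lambda)=\int_Ke^{i(\widetilde A(x),\gamma)}\sin\bigl(\vartheta_\gamma-|\gamma|\widetilde V(x)\bigr)\,dx .
$$
Theorems 1 and 2 are deduced from the next result, which is proved in Section 3.
\vskip0.2cm

{\bf Theorem 3.} {\it Let $\varepsilon=1/(40n^2)$. For each of the operators $(1)$ and $(2)$ and all large $\lambda$,
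\begin{equation}
\mathcal N_0(\lambda+\eta)-\mathcal N_0(\lambda-\eta)\leq C\eta\lambda^{n-1},\qquad\lambda^{-n}\leq\eta\leq1/4. \tag{3}
\end{equation}
Moreover, as $\lambda\to+\infty$,
\begin{equation}
\mathcal N_\gamma(\lambda)=\frac{2M_0\,\lambda^{(n-1)/2}}{(2\pi|\gamma|)^{(n+1)/2}}\bigl(J(\gamma,\lambda)+o(1)\bigr) \tag{4}
\end{equation}
uniformly in $\gamma\in\Lambda$ with $0<|\gamma|\leq\lambda^\varepsilon$.}
\vskip0.2cm

We need a vector $\gamma$ for which $J$ is not small. The averages of the potentials are made small as in the proof of Theorem 3 in [1]. The treatment of the phase is adapted from [4,13].
\vskip0.2cm

{\bf Lemma 1.} {\it Let $A$ and $V$ have mean value zero, and let $\varepsilon'>0$. There is $c>0$ such that, for every large $\lambda$, some $\gamma\in\Lambda$ satisfies $0<|\gamma|\leq\lambda^{\varepsilon'}$ and $|J(\gamma,\lambda)|\geq c$. If $n\not\equiv1\pmod4$, then $\gamma$ can be taken from a fixed pair of vectors.}
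\vskip0.2cm

{\bf Proof.} For $j\in{\mathbb N}$ and $l\in\{1,2,3\}$, put
$$
\gamma(j,l)=l\mathbf a_1+j\mathbf a_2+\dots+j^{n-1}\mathbf a_n .
$$
Suppose that $N\in\Lambda^*\setminus\{0\}$ is orthogonal to $\gamma(j,l)$, and let $m_r=(N,\mathbf a_r)/2\pi$. The first nonzero integer among $lm_1,m_2,\dots,m_n$ is divisible by $j$, so $|N|\geq cj$. Hence, for $\gamma=\gamma(j,l)$ and for $\gamma=2\gamma(j,l)$,
\begin{equation}
\bigl|\,|K|^{-1}J(\gamma,\lambda)-\sin\vartheta_\gamma\bigr|\leq Cj^{n-1}\sum_{|N|\geq cj}(|A_N|+|V_N|). \tag{5}
\end{equation}
The right-hand side does not depend on $\lambda$ and tends to zero as $j\to\infty$.

Let $n\not\equiv1\pmod4$. The number $\vartheta_{2\gamma}-2\vartheta_\gamma=(n-1)\pi/4$ is at distance at least $\pi/4$ from $\pi\Z$. Therefore one of $\vartheta_\gamma$, $\vartheta_{2\gamma}$ is at distance at least $\pi/12$ from $\pi\Z$. It suffices to take $\gamma=\gamma(j,1)$ with a fixed large $j$.

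Let $n\equiv1\pmod4$, so that $|\sin\vartheta_\gamma|=|\sin\lambda|\gamma||$. For large $j$, the function
$$
f(j)=|\gamma(j,1)|-2|\gamma(j,2)|+|\gamma(j,3)|
$$
is a convergent Laurent series in $1/j$. Treating $l$ as a real variable, we have
$$
\partial_l^2|\gamma|=|\gamma|^{-1}\bigl(|\mathbf a_1|^2-(\mathbf a_1,\gamma)^2|\gamma|^{-2}\bigr).
$$
Since $\mathbf a_1$ and $\mathbf a_n$ are not parallel, $f(j)\sim c_0j^{1-n}$ with $c_0>0$. The finite difference of order $q$ therefore satisfies $\Delta^qf(j)\sim c_qj^{1-n-q}$ with $c_q\neq0$.

Fix $q$ with $(n-1)/(n-1+q)<\varepsilon'$. For large $\lambda$ there is an integer $j\asymp\lambda^{1/(n-1+q)}$ such that $1\leq\lambda|\Delta^qf(j)|\leq2$. The number $\lambda\Delta^qf(j)$ is an integer combination of the numbers $\lambda|\gamma(j',l)|$, $j\leq j'\leq j+q$, and the moduli of the coefficients add up to $2^{q+2}$. One of these numbers is thus at distance at least $2^{-q-2}$ from $\pi\Z$. We apply (5) to the corresponding vector. \hfill$\square$
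\vskip0.2cm

{\bf Proof of Theorems 1 and 2.} The operator $-\widehat D$ again has form (1), with the matrices $-\widehat\alpha_j$, so we consider only $\lambda>0$. Subtracting the mean values of $A$ and $V$ shifts the quasimomentum and the energy. We may therefore assume that these mean values vanish. By (4) and Lemma 1, for each large $\lambda$ there is $\gamma\neq0$ with $|\mathcal N_\gamma(\lambda)|\geq c\lambda^\sigma$.

A real function $f$ on $K^*$ satisfies
$$
|\langle e^{i(k,\gamma)}f\rangle|\leq\langle|f-\langle f\rangle|\rangle\leq2\min\bigl\{\sup f-\langle f\rangle,\ \langle f\rangle-\inf f\bigr\}.
$$
Since $\mathcal N(\mu;k)$ is monotone in $\mu$, estimate (3) also bounds $|\mathcal N_\gamma(\lambda\pm\eta)-\mathcal N_\gamma(\lambda)|$. Consequently,
$$
\max_{k\in K^*}\mathcal N(\lambda-\eta;k)-\min_{k\in K^*}\mathcal N(\lambda+\eta;k)\geq|\mathcal N_\gamma(\lambda)|-2C\eta\lambda^{n-1}\geq\frac c2\,\lambda^\sigma
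$$
for $\eta=c(4C)^{-1}\lambda^{\sigma-n+1}$. Let $\nu$ exceed this minimum and not exceed this maximum. By continuity, the range of $E_\nu$ contains $[\lambda-\eta,\lambda+\eta]$ in case (1) and $[(\lambda-\eta)^2,(\lambda+\eta)^2]$ in case (2).

Finally, the spectrum is the union of the intervals $E_\nu(\overline{K^*})$, and only finitely many of them meet a bounded set. The number of gaps is thus finite. \hfill$\square$
\vskip0.2cm

{\bf 2.} From now on, $\lambda$ is large and
$$
\delta=2n\varepsilon=\frac1{20n},\qquad R=\lambda^{2\varepsilon},\qquad\Sigma_a=\{\xi\in\R^n:\bigl||\xi|-\lambda\bigr|\leq a\lambda\}.
$$
Note that $R^n=\lambda^\delta$. We write $\omega=\xi/|\xi|$. The {\it momenta} of a function are the points of the support of its Fourier transform. A number, vector, or operator is {\it negligible} if its norm is $O(\lambda^{-L})$ for every $L$, uniformly in the other parameters involved.

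Fix $\chi_0\in C^\infty(\R;[0,1])$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We set
$$
\chi(\xi)=\chi_0\bigl(4\bigl||\xi|/\lambda-1\bigr|\bigr),\qquad\theta(\xi)=\chi_0\bigl(10\bigl||\xi|/\lambda-1\bigr|\bigr).
$$
To treat both operators together, we put $p(\xi)=\lambda p_0(|\xi|/\lambda)$ and $\widehat P=P(\widehat\xi)$, where
$$
\begin{array}{lll}
p_0(s)=s,&P(\xi)=\frac12\bigl(\widehat I+\sum_j\omega_j\widehat\alpha_j\bigr)&\text{in case (1)},\\[4pt]
p_0(s)=(1+s^2)/2,\quad&P(\xi)=\widehat I&\text{in case (2)}.
\end{array}
$$
The projection $P(\xi)$ has rank $M_0$, and $p_0(1)=p_0'(1)=1$.

Let $S^m$ be the class of matrix symbols $b(x,\xi)=\sum_{N\in\Lambda^*}b_N(\xi)e^{i(N,x)}$, depending on $\lambda$, such that
\begin{equation}
\|\partial_x^\alpha\partial_\xi^\beta b\|\leq C_{\alpha\beta}\,\lambda^{m+\varepsilon|\alpha|-(1-\delta)|\beta|}. \tag{6}
\end{equation}
Supports of symbols refer to the variable $\xi$. We use the Weyl quantization
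$$
\Op(b)\bigl(e^{i(\xi,x)}u\bigr)=\sum_Ne^{i(\xi+N,x)}\,b_N(\xi+N/2)\,u,\qquad u\in{\mathbb C}^M,
$$
which takes Hermitian symbols to self-adjoint operators. Properties (a) and (b) below are Theorems 18.6.3 and 18.5.4 in [18], applied entrywise with the constant metric $\lambda^{2\varepsilon}|dx|^2+\lambda^{2\delta-2}|d\xi|^2$. Properties (c) and (d) follow from the definitions.
\vskip0.1cm

(a) If $b\in S^m$, then $\|\Op(b)\|\leq C\lambda^m$.

(b) If $b\in S^m$ and $b'\in S^{m'}$, then the symbol of $\Op(b)\Op(b')$ has an asymptotic expansion with zeroth term $bb'$. The $l$th term is a linear combination of products of derivatives of $b$ and $b'$. This term, and the remainder after the preceding terms, belong to $S^{m+m'-9l/10}$. In particular, the commutator has order $m+m'-9/10$ if one of the two symbols is scalar.

(c) The harmonics of $b\in S^m$ with $|N|>R$ form a symbol in $\bigcap_LS^{-L}$. If they vanish, we say that $b$ has {\it range} $R$.

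(d) If $b$ has range $R$ and is supported in $\Sigma_{1/2}$, then the symbol of $[p(\widehat\xi),\Op(b)]$ has coefficients $d_Nb_N$, where
\begin{equation}
d_N(\xi)=p(\xi+N/2)-p(\xi-N/2)=(N,\nabla p(\xi))+O(R^3\lambda^{-2}). \tag{7}
\end{equation}
Each derivative in $\xi$ improves the bounds for both terms on the right by a factor $\lambda^{-1}$.
\vskip0.1cm

The sign $\equiv$ means equality up to an operator of norm $O(\lambda^{-L})$, where $L$ can be prescribed arbitrarily. In such equalities we terminate all expansions sufficiently late and discard the harmonics with $|N|>R$ without further comment. The symbol of a product then vanishes on every open set of $\xi$ on which one of the factors vanishes.

Let $\widehat T_0$ be $p(\widehat\xi)$ or $\widehat D_0$. Let $\psi$ be a Hermitian symbol of range $R$, supported in $\Sigma_{1/2}$, which either has negative order or is scalar and belongs to $S^{2\delta}$. Denote the symbol of $i[\Op(\psi),\Op(b)]$ by $\ad_\psi b$. By (b), $\ad_\psi$ lowers the order. If $b,g\in S^0$ and $i[\Op(\psi),\widehat T_0]=-\Op(g)$, then Taylor's formula gives
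\begin{equation}
\begin{split}
&e^{i\Op(\psi)}\bigl(\widehat T_0+\Op(b)\bigr)e^{-i\Op(\psi)}\\
&\qquad\equiv\widehat T_0+\Op\Bigl(b-g+\sum_{l\geq1}\ad_\psi^{\,l}\Bigl(\frac b{l!}-\frac g{(l+1)!}\Bigr)\Bigr).
\end{split}\tag{8}
\end{equation}
The exponentials are unitary, so the Taylor remainder is bounded by the norms of the first omitted commutators.

A {\it model operator} is an operator $\widehat G=p(\widehat\xi)+\Op(b)$ that commutes with $\widehat P$, where $b$ is Hermitian, has range $R$, is supported in $\Sigma_{1/2}$, and satisfies
\begin{equation}
b-v\widehat I\in S^{-1/2},\qquad v(x,\xi)=\chi(\xi)\bigl(V(x)-(A(x),\nabla p(\xi))\bigr). \tag{9}
\end{equation}
The functions with momenta in $\Sigma_{2/3}$ form an invariant subspace of $\widehat G$, and $\widehat G=p(\widehat\xi)$ on its orthogonal complement. In Section 3, operators (1) and (2) are reduced to model operators.
\vskip0.2cm

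{\bf Lemma 2.} {\it Let $\widehat T=p(\widehat\xi)+\Op(z)$, where $z\in S^0$ is Hermitian, has range $R$, and is supported in $\Sigma_{1/2}$. Let $s\in\R$, and let the momenta of a unit vector $u$ satisfy $|p(\xi)-s|\leq C\lambda^{1/2}$. Then, for all $j\in{\mathbb N}$ and $t\in\R$,
$$
\|(\widehat T-s)^ju\|+\|(p(\widehat\xi)-s)^je^{-it\widehat T}u\|\leq C_j\lambda^{j/2}.
$$
The same holds in each fiber.}
\vskip0.2cm

{\bf Proof.} Put $X=\lambda^{-1/2}(p(\widehat\xi)-s)$ and $X'=\lambda^{-1/2}(\widehat T-s)$. By (a) and (d), the operator $X'-X$ and its repeated commutators with $X$ have norms $o(1)$. Moving the powers of $X$ to the right, we obtain $(X')^j=X^j+\sum_{l<j}B_lX^l$ with $\|B_l\|=o(1)$. The norms $\|X^jw\|+\|w\|$ and $\|(X')^jw\|+\|w\|$ are therefore uniformly equivalent. The second is preserved by $e^{-it\widehat T}$. \hfill$\square$
\vskip0.2cm

The next theorem contains the cap construction.
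\vskip0.2cm

{\bf Theorem 4.} {\it Let $\widehat G$ be a model operator. There is $C_0>0$ with the following property. Let $\xi_0\in\Sigma_{1/4}$ and $|t|\leq\lambda^{n+1}$, and let $u$ be a unit vector with momenta in the ball $|\xi-\xi_0|\leq\lambda^{1/2}$. Then the part of $e^{-it\widehat G}u$ with momenta outside the ball $|\xi-\xi_0|\leq C_0\lambda/R$ is negligible.}
\vskip0.2cm

{\bf Proof.} Let $\omega_0=\xi_0/|\xi_0|$. By Minkowski's convex body theorem, there is $\gamma\in\Lambda\setminus\{0\}$ such that
$$
0\leq(\gamma,\omega_0)\leq CR^{n-1},\qquad|\gamma-(\gamma,\omega_0)\omega_0|\leq(10R)^{-1}.
$$
Put $e=\gamma/|\gamma|$ and $r=(R|\gamma|)^{-1}$. Then $|e-\omega_0|<r/4$ and $c\lambda^{-\delta}\leq r\leq C/R$. The function $\chi_e(\xi)=\chi_0(|\omega-e|/r)$ satisfies (6) with $m=0$ on $\Sigma_{1/2}$.

If $|\omega-e|\leq2r$, $|N|\leq R$, and $(N,\gamma)\neq0$, then
$$
|(N,\omega)|\geq2\pi|\gamma|^{-1}-2rR>\pi|\gamma|^{-1}.
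$$
For these $N$, it follows from (7) that on $\Sigma_{1/2}\cap\operatorname{supp}\chi_e$
\begin{equation}
|d_N|\geq|\gamma|^{-1},\qquad|\partial_\xi^\beta d_N^{-1}|\leq C_\beta|\gamma|\,(R|\gamma|/\lambda)^{|\beta|}. \tag{10}
\end{equation}
Given a Hermitian symbol $h\in S^m$ of range $R$ supported in $\Sigma_{1/2}$, we define
$$
\psi[h]=\chi_e\sum_{(N,\gamma)\neq0}\frac{h_N}{i\,d_N}\,e^{i(N,x)}.
$$
The sum has $O(\lambda^\delta)$ terms, and $R|\gamma|\leq C\lambda^\delta$. Hence $\psi[h]\in S^{m+2\delta}$ by (10). This symbol is Hermitian, it is scalar if $h$ is scalar, and
$$
i[\Op(\psi[h]),p(\widehat\xi)]=-\Op\bigl(\chi_e(h-\widetilde h)\bigr),
$$
where the tilde denotes the average along $\gamma$.

We first apply (8) to $\widehat G$ with the scalar symbol $\psi[v]$. In this case $\ad_\psi$ lowers the order by at least $9/10-2\delta>1/2$. The result is an operator $p(\widehat\xi)+\Op(z+y+h)$ with $z=\chi_e\widetilde v$, $y=(1-\chi_e)v$, and $h\in S^{-1/2}$. These Hermitian symbols are supported in $\Sigma_{1/2}$ and have the following properties:

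1. $z=\widetilde z$, and $z$ is a scalar symbol in $S^0$ plus a symbol in $S^{-1/2}$;

2. $y\in S^0$, and $y=0$ for $|\omega-e|<r$;

3. $h\in S^m$ with $m\leq-1/2$.

\noindent Given any such triple, we apply (8) with $\psi=\psi[h]$ and put
$$
z'=z+\chi_e\widetilde h,\qquad y'=y+(1-\chi_e)h+\sum_{l\geq1}\frac1{l!}\ad_\psi^{\,l}y .
$$
The remaining terms, whose sum we call $h'$, are repeated commutators of $\psi$ with $z$, $h$, and $\chi_e(h-\widetilde h)$. By properties 1 and 3, their order is at most $m+2\delta-1/2<m-1/4$. Thus $(z',y',h')$ has the same three properties, and the order of the last symbol has decreased by $1/4$.

For any $L$, finitely many steps therefore give a unitary operator $\widehat U$ such that
\begin{equation}
\widehat U\widehat G\widehat U^*=\widehat T+\Op(y)+O(\lambda^{-L}),\qquad\widehat T=p(\widehat\xi)+\Op(z), \tag{11}
\end{equation}
where $z$ and $y$ have properties 1 and 2. In particular, $\widehat T$ commutes with $(e,\widehat\xi)$.

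Each factor $e^{i\Op(\psi)}$ of $\widehat U$ has $\|\Op(\psi)\|\leq C\lambda^{2\delta}$. The terms of its exponential series with index greater than $\lambda^{1/4}$ have a negligible sum. The other terms shift momenta by at most $R\lambda^{1/4}$. Hence, up to negligible errors, $\widehat U$ and $\widehat U^*$ shift momenta by at most $\lambda^{1/2}$. We can thus replace $\widehat Uu$ by a vector $w_0$ with momenta in the ball $|\xi-\xi_0|\leq2\lambda^{1/2}$.

Let $w(t)=e^{-it\widehat T}w_0$. All its momenta satisfy $|(e,\xi-\xi_0)|\leq2\lambda^{1/2}$. By Lemma 2 and Chebyshev's inequality, apart from a negligible part of $w(t)$, they also satisfy $|p(\xi)-p(\xi_0)|\leq\lambda^{3/4}$. For such $\xi$ we have $\bigl||\xi|-|\xi_0|\bigr|\leq C\lambda^{3/4}$ and
$$
|\omega-e|^2=2-2\,\frac{(e,\xi)}{|\xi|}=|\omega_0-e|^2+O(\lambda^{-1/4})\leq\frac{r^2}4 .
$$
Since $R=o(\lambda r)$, the vector $\Op(y)w(t)$ is negligible, uniformly in $t$. Duhamel's formula and (11) now give
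$$
\|e^{-it\widehat G}u-\widehat U^*w(t)\|\leq C_L(1+|t|)\lambda^{-L}.
$$
The momenta just described lie within $C\lambda/R$ of $\xi_0$, and $L$ is arbitrary. Theorem 4 is proved. \hfill$\square$
\vskip0.2cm

A wave with nearly constant momentum does not return to its starting point. We prove this with an exponential weight, that is, with a complex quasimomentum, in the manner of Combes and Thomas.
\vskip0.2cm

{\bf Theorem 5.} {\it Let $\widehat G$ be a model operator. The integral kernel $X_t(x,y)$ of $e^{-it\widehat G}\widehat P\theta(\widehat\xi)$ is negligible for $2|x-y|+6\leq|t|\leq\lambda^{n+1}$.}
\vskip0.2cm

{\bf Proof.} Split $\theta$ into $O(\lambda^{n/2})$ functions $\theta'$, each supported in a ball of radius $\lambda^{1/2}$ and satisfying $|\partial^\beta\theta'|\leq C_\beta\lambda^{-|\beta|/2}$. It suffices to treat one of them. Let $\xi_0\in\Sigma_{1/4}$ be the center of its ball. Put $\omega_0=\xi_0/|\xi_0|$ and $\mathsf v=\nabla p(\xi_0)$. Then $\mathsf v=|\mathsf v|\omega_0$ and $|\mathsf v|\geq3/4$. We consider $t>0$; for $t<0$ the weight below is inverted.

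Let $\ell=2C_0\lambda/R$ and $p_1(\xi)=p(\xi_0)+(\mathsf v,\xi-\xi_0)$. Consider the symbol
$$
b_*=\chi_0(|\xi-\xi_0|/\ell)\,\bigl((p-p_1)\widehat I+b\bigr).
$$
The operators $\widehat G$ and $p_1(\widehat\xi)+\Op(b_*)$ agree on functions with momenta in the ball $|\xi-\xi_0|\leq\ell/2$. Integration by parts bounds the kernel of $\Op(b_*)$ by $\mathcal K(x-y)$, where, for any $j$,
$$
\mathcal K(x)=C_j\ell^{n+2}\lambda^{-1}(1+\ell|x|)^{-j}+C_j\lambda^n(1+\lambda^{1-\delta}|x|)^{-j}.
$$
In particular,
$$
\int|x|\,\mathcal K(x)\,dx\leq C\bigl(\ell/\lambda+\lambda^{(n+1)\delta-1}\bigr)=o(1).
$$
Let $\widehat B_*$ be obtained from $\Op(b_*)$ by setting its kernel equal to zero for $|x-y|>\lambda^{-1/2}$. This operator is self-adjoint and differs negligibly from $\Op(b_*)$. Put $\widehat G_*=p_1(\widehat\xi)+\widehat B_*$.

On functions with momenta in $\Sigma_{2/3}$, the difference $\widehat G-\widehat G_*$ has norm $O(\lambda)$. Therefore, by Theorem 4 and Duhamel's formula, $(e^{-it\widehat G}-e^{-it\widehat G_*})\theta'(\widehat\xi)$ is negligible for $|t|\leq\lambda^{n+1}$.

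For $\varkappa=\lambda^{1/2}$, Schur's test gives
$$
e^{-\varkappa(x,\omega_0)}\widehat G_*e^{\varkappa(x,\omega_0)}=\widehat G_*-i\varkappa|\mathsf v|+\widehat B',\qquad\|\widehat B'\|\leq2\varkappa\int|x|\,\mathcal K(x)\,dx=o(\varkappa).
$$
Expanding the evolution in the Dyson series with respect to $\widehat B_*$, we may conjugate it term by term. Since $\widehat G_*$ is self-adjoint, we obtain
\begin{equation}
\bigl\|e^{-\varkappa(x,\omega_0)}e^{-it\widehat G_*}e^{\varkappa(x,\omega_0)}\bigr\|\leq e^{-\varkappa t/2},\qquad t\geq0. \tag{12}
\end{equation}

The entries of the kernel of $e^{-it\widehat G}\widehat P\theta'(\widehat\xi)$ at $(x,y)$ are inner products $(f_x,e^{-it\widehat G}f'_y)$. Here $f_x$ is a column of $\chi_0(|\widehat\xi|/2\lambda)\delta_x\widehat I$, and $f'_y$ is a column of $\widehat P\theta'(\widehat\xi)\delta_y\widehat I$. These functions have norms $O(\lambda^{n/2})$ and are negligible outside the unit balls centered at $x$ and $y$, respectively. We replace $\widehat G$ by $\widehat G_*$ and then restrict the functions to these balls. By (12), the inner product is at most
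$$
C\lambda^n\exp\bigl(\varkappa(|x-y|+2-t/2)\bigr)\leq C\lambda^ne^{-\varkappa}.
$$
Theorem 5 is proved. \hfill$\square$
\vskip0.2cm

{\bf 3.} For a model operator $\widehat G$, let $\mathcal N^G(\mu;k)$ be the number of eigenvalues not exceeding $\mu$ of $\widehat G(k)$ on the range of $\widehat P(k)$. Its Fourier coefficients $\mathcal N^G_\gamma(\mu)$ are defined as before. The first step in the proof of the next lemma is the Foldy--Wouthuysen transformation.
\vskip0.2cm

{\bf Lemma 3.} {\it For each of the operators $(1)$ and $(2)$, there are a model operator $\widehat G$ and an integer $\nu_0$ such that
\begin{equation}
\mathcal N^G(\mu'-\lambda^{-n};k)\leq\mathcal N(\mu;k)-\nu_0\leq\mathcal N^G(\mu'+\lambda^{-n};k) \tag{13}
\end{equation}
for $k\notin\Lambda^*$ and $|\mu-\lambda|\leq1/4$, where $\mu'=\lambda p_0(\mu/\lambda)$.}
\vskip0.2cm

{\bf Proof.} In case (1), put $\mathcal V=\widehat D-\widehat D_0$, $P_+=P$, and $P_-=\widehat I-P$. Then $\widehat D\equiv\widehat D_0+\Op(z+y+h)$ with $z=0$, $y=(1-\chi)\mathcal V$, and $h=\chi\mathcal V$.

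More generally, let $z\in S^0$ and $h\in S^m$, $m\leq0$, be Hermitian symbols of range $R$ supported in $\Sigma_{1/2}$, and let $\Op(z)$ commute with $\widehat P$. Writing $\xi^\pm=\xi\pm N/2$, we set
$$
\psi_N(\xi)=\frac{P_+(\xi^+)h_N(\xi)P_-(\xi^-)-P_-(\xi^+)h_N(\xi)P_+(\xi^-)}{i\,(|\xi^+|+|\xi^-|)} .
$$
The symbol $\psi$ is Hermitian and belongs to $S^{m-1+\delta}\subset S^{m-1/2}$. Moreover, $i[\Op(\psi),\widehat D_0]=-\Op(g)$, where
$$
\Op(g)=\widehat P_+\Op(h)\widehat P_-+\widehat P_-\Op(h)\widehat P_+ .
$$
Formula (8) gives an operator of the same form, with $z+h-g$ in place of $z$, the same $y$, and a new $h\in S^{m-1/2}$. After $2n+2$ steps, we find that $\widehat D$ is conjugate, by a periodic unitary operator, to $\widehat D_0+\Op(z+y)+O(\lambda^{-n-1})$.

We have $P\widehat\alpha_jP=\omega_jP$ and $P\widehat WP=0$. The symbol of $\widehat P\Op(z)\widehat P$ is therefore $vP$ modulo $S^{-1/2}$. We put
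$$
\widehat T_0=\widehat D_0,\qquad\widehat B=\widehat P\Op(z)\widehat P,\qquad\widehat Y=\widehat P_-\Op(z)\widehat P_-+\Op(y).
$$
Then $\widehat G=|\widehat\xi|+\widehat B+\widehat P_-\Op(v)\widehat P_-$, with $v$ truncated to range $R$, is a model operator. The operator $\widehat T_0+\widehat B$ equals $\widehat G>0$ on the range of $\widehat P$ and equals $-|\widehat\xi|$ on its orthogonal complement.

In case (2), we have
$$
\frac{\widehat H+\lambda^2}{2\lambda}=p(\widehat\xi)+\Op(b_1),\qquad b_1=-\frac{(A,\xi)}\lambda\,\widehat I+\frac{|A|^2\widehat I+\widehat Q}{2\lambda}.
$$
Let $b$ be $\chi b_1$ truncated to range $R$. We put $\widehat T_0=p(\widehat\xi)$, $\widehat B=\Op(b)$, and $\widehat Y=\Op(b_1-b)$. Then $\widehat G=\widehat T_0+\widehat B$ is a model operator.

In both cases we now remove $\widehat Y$, working in a fixed fiber. Let $\Pi_j$ be the spectral projection of $\widehat T_0$ onto $\{E:|E-\lambda|>j\lambda^{1/2}\}$, and let $\|u\|_*=\|(1+|\widehat\xi|/\lambda)u\|$. For each fixed $j\geq1$, the operators $\widehat Y(1-\Pi_j)$ and $\Pi_{j+1}\widehat B(1-\Pi_j)$ are negligible. For $|E-\lambda|\leq1$, we also have
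$$
\|\widehat Bu\|+\|\widehat Yu\|\leq C\|u\|_*,\qquad\|\Pi_ju\|_*\leq C\lambda^{-1/2}\|\Pi_j(\widehat T_0-E)u\| .
$$
Let $u$ be a normalized eigenfunction of $\widehat T_0+\widehat B+s\widehat Y$, $0\leq s\leq1$, with such an eigenvalue $E$. Then $\|\Pi_1u\|_*\leq C\lambda^{-1/2}\|u\|_*$, whence $\|u\|_*\leq C$. Up to negligible terms,
$$
\|\Pi_{j+1}u\|_*\leq C\lambda^{-1/2}\|\Pi_ju\|_* .
$$
Iterating, we see that $\widehat Yu$ is negligible.

By analytic perturbation theory, the ordered eigenvalues are piecewise analytic in $s$, with derivatives of the form $(u,\widehat Yu)$. Those in $[\lambda-1,\lambda+1]$ thus move by a negligible amount. This gives (13) in case (2), with $\nu_0=0$.

In case (1), the conjugation error moves the eigenvalues by $O(\lambda^{-n-1})$. All deformations are continuous in $k$, so they carry the enumeration for $\widehat D$ to a continuous enumeration for $\widehat T_0+\widehat B$. Let $\nu_0$ be the index of the largest negative eigenvalue of $(\widehat T_0+\widehat B)(k)$. It is constant on $\R^n\setminus\Lambda^*$, because this set is connected and zero is not an eigenvalue there. This proves (13). \hfill$\square$
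\vskip0.2cm

Short times are treated by the usual geometrical optics construction.
\vskip0.2cm

{\bf Lemma 4.} {\it Let $\widehat G$ be a model operator, and let $C_1>0$ be fixed. For $|t|\leq C_1\lambda^\varepsilon$,
$$
e^{-it\widehat G}\widehat P\theta(\widehat\xi)\equiv\Op(a(t))\,e^{-itp(\widehat\xi)} .
$$
Here $a(t)$ is supported in $\Sigma_{1/5}$, $\partial_t^la\in S^{l\varepsilon}$ for all $l\geq0$, and $a-a^{(0)}\in S^{\varepsilon-1/2}$, where
\begin{equation}
\begin{gathered}
a^{(0)}=\theta(\xi)P(\xi)e^{-i\Phi(t,x,\xi)},\\
\Phi(t,x,\xi)=\int_0^tv(x-s\nabla p(\xi),\xi)\,ds .
\end{gathered}\tag{14}
\end{equation}}

{\bf Proof.} Let $\mathcal L=\partial_t+(\nabla p,\nabla_x)+iv$. For a symbol $a(t)$ supported in $\Sigma_{1/5}$, properties (b)--(d) and (9) give
$$
(\partial_t+i\widehat G)\Op(a)e^{-itp(\widehat\xi)}\equiv\Op(\mathcal La+\mathcal Ra)\,e^{-itp(\widehat\xi)} .
$$
The linear map $\mathcal R$ does not depend on $t$, does not enlarge supports, and takes $S^m$ to $S^{m-1/2}$.

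Since $|\partial_x^\alpha\partial_\xi^\beta v|\leq C_{\alpha\beta}\lambda^{-|\beta|}$, we have $|\partial_x^\alpha\partial_\xi^\beta\Phi|\leq C_{\alpha\beta}\lambda^{\varepsilon-(1-\varepsilon)|\beta|}$. As $2\varepsilon\leq\delta$, it follows that $e^{-i\Phi}\in S^0$. Also, $\mathcal La^{(0)}=0$ and $a^{(0)}(0)=\theta P$.

The solution of $\mathcal La=f$, $a(0)=0$, is
$$
a(t,x,\xi)=\int_0^te^{-i\Phi(t-s,x,\xi)}f\bigl(s,x-(t-s)\nabla p(\xi),\xi\bigr)\,ds .
$$
It belongs to $S^{m+\varepsilon}$ if $f\in S^m$. We solve $\mathcal La^{(j+1)}=-\mathcal Ra^{(j)}$, $a^{(j+1)}(0)=0$, successively. Then $a^{(j)}\in S^{j(\varepsilon-1/2)}$, and the equations show that each derivative in $t$ costs at most $\lambda^\varepsilon$. A sufficiently long sum of the $a^{(j)}$ has the required properties, by Duhamel's formula. \hfill$\square$
\vskip0.2cm

{\bf Proof of Theorem 3.} Take $\widehat G$ from Lemma 3. For $\gamma\in\Lambda$, define a measure $\rho_\gamma$ on $\R$ and its Fourier transform by
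$$
\rho_\gamma(\mathcal O)=\Bigl\langle e^{i(k,\gamma)}\Tr\bigl(\mathbf 1_{\mathcal O}(\widehat G)\widehat P\theta(\widehat\xi)\bigr)(k)\Bigr\rangle,\qquad w_\gamma(t)=\int e^{-itE}\,d\rho_\gamma(E).
$$
The measure $\rho_0$ is nonnegative and supported in $[0,2\lambda]$, and $|\rho_\gamma|\leq\rho_0$. Since $\|\widehat G-p(\widehat\xi)\|\leq C$, comparison with the free eigenvalues shows that every unit interval has $\rho_0$-measure at most $C\lambda^{n-1}$.

Computing the trace in the basis of plane waves, we obtain
$$
w_\gamma(t)=\int_K\tr X_t(x+\gamma,x)\,dx .
$$
Hence, by Theorem 5,
\begin{equation}
w_\gamma(t)\ \text{ is negligible for }\ 2|\gamma|+6\leq|t|\leq\lambda^{n+1}. \tag{15}
\end{equation}

We first relate $\rho_\gamma$ to the counting function. Let $|\mu-\lambda|\leq1$, and consider the diagonal entries of $\mathbf 1_{(-\infty,\mu]}(\widehat G(k))$ at normalized plane waves with momentum $\xi\notin\Sigma_{1/10}$. Up to negligible errors, they equal $1$ if $|\xi|<\lambda$ and $0$ if $|\xi|>\lambda$. This is exact for $\xi\notin\Sigma_{2/3}$, and it follows from Lemma 2 for the other $O(\lambda^n)$ momenta.

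Let $\theta_-=(1-\theta)\mathbf 1_{\{|\xi|<\lambda\}}$, which is a fixed smooth compactly supported function of $\xi/\lambda$. Up to a negligible term,
\begin{equation}
\mathcal N^G_\gamma(\mu)=\rho_\gamma((-\infty,\mu])+\frac{M_0|K|}{(2\pi)^n}\int\theta_-(\xi)e^{i(\xi,\gamma)}\,d\xi . \tag{16}
\end{equation}
The last integral does not depend on $\mu$, and it is negligible for $\gamma\neq0$.

Choose an even function $g\in C_0^\infty(\R)$ with $g(0)=1$ such that
$$
\phi(E)=\frac1{2\pi}\int g(t)e^{itE}\,dt
$$
is nonnegative, and positive on $[-1,1]$. Put $\phi_\eta(E)=\eta^{-1}\phi(E/\eta)$. For $\lambda^{-n}\leq\eta\leq1$,
$$
(\rho_0*\phi_\eta)(E)=\frac1{2\pi}\int g(\eta t)e^{itE}w_0(t)\,dt .
$$
By (15), we can insert the factor $\chi_0(|t|/6)$ with a negligible error. The result is the convolution of $\rho_0$ with a function that is bounded in the Schwartz class, uniformly in $\eta$. It is therefore $O(\lambda^{n-1})$. By positivity,
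\begin{equation}
\rho_0([E-\eta,E+\eta])\leq C\eta\lambda^{n-1},\qquad E\in\R,\quad\lambda^{-n}\leq\eta\leq1. \tag{17}
\end{equation}
Estimate (3) follows from (13), (16), and (17).

Now let $0<|\gamma|\leq\lambda^\varepsilon$, $\eta=\lambda^{-n}$, and $F=\mathbf 1_{[-\lambda,\lambda]}*\phi_\eta$. On $[0,2\lambda]$ we have $|F(E)-\mathbf 1_{[-\lambda,\lambda]}(E)|\leq C(1+|E-\lambda|/\eta)^{-2}$. Thus (13), (16), and (17) yield
\begin{equation}
\begin{split}
\mathcal N_\gamma(\lambda)&=\int F\,d\rho_\gamma+O(\lambda^{-1})\\
&=\frac1{2\pi}\int g(\eta t)\,\frac{e^{it\lambda}-e^{-it\lambda}}{it}\,w_\gamma(t)\,dt+O(\lambda^{-1}).
\end{split}\tag{18}
\end{equation}

Choose $C_1>2$, depending only on $\Lambda$, with $C_1|\gamma|\geq2|\gamma|+6$ for all $\gamma\neq0$. By (15), the region $|t|\geq C_1|\gamma|$ contributes negligibly to (18). For $|t|\leq2C_1|\gamma|$, we use Lemma 4. The fibers of the operators in that lemma have rank $O(\lambda^n)$, so for any prescribed $L$
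$$
w_\gamma(t)=\frac{|K|}{(2\pi)^n}\int e^{i(\xi,\gamma)-itp(\xi)}\,\overline a(t,\xi)\,d\xi+O(\lambda^{-L}),
$$
where $\overline a$ is the mean value of $\tr a$ in $x$. On the support of $\overline a$ we have $|\nabla p|\leq6/5$. Integration by parts in $\xi$ therefore shows that $w_\gamma(t)$ is also negligible for $|t|\leq|\gamma|/2$.

We may consequently insert into (18) a factor $\beta(t/|\gamma|)$, where $\beta$ is a fixed smooth function, equal to $1$ for $1/2\leq|\tau|\leq C_1$ and supported in $1/4\leq|\tau|\leq2C_1$. Put $t=|\gamma|\tau$, $\xi=\lambda\zeta$, and $e=\gamma/|\gamma|$. Then
$$
\mathcal N_\gamma(\lambda)=\frac{|K|\lambda^n}{(2\pi)^{n+1}}\iint\bigl(e^{i\lambda|\gamma|\varphi_+}-e^{i\lambda|\gamma|\varphi_-}\bigr)\,\mathcal A(\tau,\zeta)\,d\zeta\,d\tau+O(\lambda^{-1}),
$$
where
$$
\varphi_\pm=(\zeta,e)-\tau\bigl(p_0(|\zeta|)\mp1\bigr),\qquad\mathcal A=\frac{\beta(\tau)}{i\tau}\,g(\eta|\gamma|\tau)\,\overline a(|\gamma|\tau,\lambda\zeta).
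$$
The amplitude $\mathcal A$ is supported in a fixed compact set, and its derivatives of order $l$ are $O(\lambda^{l\delta})$.

Since $\partial_\tau\varphi_-\leq-1$, the term with $\varphi_-$ is negligible. The phase $\varphi_+$ has exactly two critical points, $(\tau,\zeta)=\pm(1,e)$, with critical values $\pm1$. At these points its Hessian splits into two blocks. The block in the variables $\tau$ and $(\zeta,e)$ has determinant $-1$ and signature $0$. The block in the other $n-1$ variables is $\mp1$ times the identity.

We apply the stationary phase formula in $n+1$ variables [19, Theorem 3.16]. After the factor $(\lambda|\gamma|)^{-(n+1)/2}$ is taken out, its remainder is at most $C(\lambda|\gamma|)^{-1}$ times the $C^{n+4}$ norm of $\mathcal A$. This is $O(\lambda^{(n+4)\delta-1})=o(1)$. The term $O(\lambda^{-1})$ can be absorbed as well, because $\lambda^{(n-1)/2}|\gamma|^{-(n+1)/2}\geq1$. We obtain
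$$
\mathcal N_\gamma(\lambda)=\frac{|K|\lambda^{(n-1)/2}}{(2\pi|\gamma|)^{(n+1)/2}}\Bigl(\mathcal A(1,e)e^{i\vartheta_\gamma}+\mathcal A(-1,-e)e^{-i\vartheta_\gamma}+o(1)\Bigr).
$$
By (9) and (14),
$$
\Phi(\pm|\gamma|,x,\pm\lambda e)=\pm|\gamma|\widetilde V(x)-(\widetilde A(x),\gamma).
$$
Lemma 4 therefore gives
$$
\mathcal A(\pm1,\pm e)=\pm\frac{M_0}{i|K|}\int_Ke^{i(\widetilde A(x),\gamma)\mp i|\gamma|\widetilde V(x)}\,dx+o(1).
$$
Substitution yields (4). Theorem 3 is proved, and with it Theorems 1 and 2. \hfill$\square$
\vskip0.2cm

Theorem 3 in [1] applies to operator (1) for $n\geq3$, since the potentials are continuous and the Fourier series of $A$ converges absolutely. Combining it with Theorem 1, we obtain the following description of the spectrum.
\vskip0.2cm

{\bf Corollary.} {\it For $n\geq3$, the spectrum of operator $(1)$ is purely absolutely continuous and equals the real line with at most finitely many bounded open intervals removed.}

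\end{document}
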